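\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Instability of uniformly-rotating vortex patches]{Instability and secondary bifurcation\\ of uniformly-rotating vortex patches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study non-radial uniformly-rotating patches (V-states) of the 2D Euler equation, far from the explicit solutions. For $m$-fold symmetric V-states with monotone lobes, we show that Kelvin's energy criterion is necessary for stability: the number of exponentially growing $m$-fold symmetric modes equals the Morse index at fixed area and angular impulse, and a positive index implies nonlinear instability. The index is at least of order $\sqrt{\log(1/\eps)}$ when the relative speed on the boundary drops to $\eps$. As a consequence, for every $m\geq3$, the global curve of V-states issuing from the disk eventually consists of nonlinearly unstable solutions, and their number of unstable modes tends to infinity. We also show that each of these curves has infinitely many secondary bifurcation points.
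\end{abstract}

\maketitle

\section{Introduction}

We consider the two-dimensional incompressible Euler equation
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp(\omega*\N)\qquad\text{in }\R^2,
\end{equation}
where $\nabla^\perp:=(-\partial_{x_2},\partial_{x_1})$ and $\N(x):=\frac1{2\pi}\log|x|$. A bounded open set $D$ is a \emph{V-state} with angular velocity $\Omega$ if $1_{R_{\Omega t}D}$ solves \eqref{euler}, where $R_\theta$ is the rotation by the angle $\theta$. For smooth $D$, this means that
\begin{equation}\label{vstate}
f:=1_D*\N-\frac\Omega2|x|^2\quad\text{is constant on each component of }\partial D.
\end{equation}

G\'omez-Serrano--Park--Shi--Yao \cite{GPSY} showed that a V-state with $\Omega\notin(0,\frac12)$ is radial, up to a translation if $\Omega=0$. The remaining range contains the Kirchhoff ellipses. It also contains the $m$-fold symmetric patches found numerically by Deem--Zabusky \cite{DZ} and constructed by Burbea \cite{Bur} and Hmidi--Mateu--Verdera \cite{HMV}, which bifurcate from the disk at $\Omega_m:=\frac{m-1}{2m}$. The proof in \cite{GPSY} rests on the first variation of the energy. Here we use the second variation to address two questions about the non-radial solutions.

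\begin{question}\label{q1}
Under what condition must a V-state be unstable? Do the Burbea branches lose their stability?
\end{question}

\begin{question}\label{q2}
Do further families of V-states bifurcate from the Burbea branches?
\end{question}

We work in the following class, in which no smallness is assumed. Let $m\geq2$, and let $S$ be the open sector $\{0<\arg x<\pi/m\}$.

\begin{definition}\label{def_monotone}
A V-state $D$ with $C^\infty$ boundary is \emph{$m$-fold monotone} if it is invariant under the reflections in the two sides of $S$, the set $\gamma:=\partial D\cap\overline S$ is a single arc with endpoints on $\partial S\setminus\{0\}$, and the outer normal satisfies $x^\perp\cdot\vec n>0$ on $\gamma\cap S$.
\end{definition}

Thus $|x|$ is strictly monotone along each half-lobe. Such a set is either one simply-connected patch or a ring of $m$ corotating patches. By \cite[Theorem A]{GPSY} we have $0<\Omega<\frac12$. Hence $\Delta f>0$ in $D$, and by Hopf's lemma the speed in the rotating frame,
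\[
\rho:=|\nabla f|=\nabla f\cdot\vec n\quad\text{on }\partial D,
\]
is positive.

\subsection{Kelvin's energy criterion}
A V-state is a critical point of the kinetic energy among patches with the same area and angular impulse $\int_D|x|^2dx$. Under a normal displacement $h$ of the boundary, the second variation of the energy with these constraints is the negative of
\begin{equation}\label{second}
\int_{\partial D}\rho h^2d\ell+\int_{\partial D}\int_{\partial D}\N(x-y)h(x)h(y)\,d\ell(x)d\ell(y).
\end{equation}
Consider the displacements that have the symmetries of Definition~\ref{def_monotone} and satisfy $\int h\,d\ell=\int|x|^2h\,d\ell=0$. The \emph{index} $n(D)$ is the largest dimension of a space of such displacements on which \eqref{second} is negative definite.

The principle that constrained maximizers are stable goes back to Kelvin. Wan \cite{Wan} and Tang \cite{Tang} proved stability theorems of this kind for small-amplitude $m$-fold V-states and for ellipses; see also Choi--Jeong \cite{CJ}. The converse does not follow from general Hamiltonian theory, since a saddle point of the energy can be linearly stable. Saffman--Szeto \cite{SS} used energy diagrams to predict the loss of stability, and the reliability of this method was examined numerically by Dritschel \cite{Dri} and Luzzatto-Fegiz--Williamson \cite{LW}. Our first result proves the converse for monotone V-states.

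\begin{theorem}[\textbf{= Theorems \ref{thm_linear} and \ref{thm_nonlinear}}]\label{thmA}
Let $D$ be an $m$-fold monotone V-state. On $m$-fold symmetric perturbations, the linearized equation has only real and purely imaginary eigenvalues, and exactly $n(D)$ of them are positive. If $n(D)\geq1$, then $D$ is nonlinearly unstable: there are patches arbitrarily close to $D$ in $C^\infty$ whose evolutions leave a fixed $L^1$ neighborhood of the set of all rigid motions of $D$.
\end{theorem}

\subsection{Patches close to stagnation}
The next result bounds the index from below. Define the scale-invariant quantities
\[
\eps(D):=\frac{\min_{\partial D}\rho}{\operatorname{diam}\gamma},\qquad T(D):=\frac1m\int_{\partial D}\frac{d\ell}{\rho}.
\]
The second is the time that a fluid particle takes to go around one lobe. At the bifurcation point from the disk it equals $4\pi$.

\begin{theorem}[\textbf{= Theorem \ref{thm_index}}]\label{thmB}
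There are constants $c_m,C_m>0$ such that every $m$-fold monotone V-state with $\eps(D)\leq1$ satisfies
\[
n(D)\geq c_m\sqrt{\log(1/\eps(D))}-C_m.
\]
In addition, every $m$-fold monotone V-state with $T(D)>8\pi k$, $k\in\mathbb N$, has $n(D)\geq k-1$. In particular it is nonlinearly unstable if $T(D)>16\pi$.
\end{theorem}

\subsection{The Burbea curves}
For $m=2$ the branch consists of ellipses, and both questions have been answered by explicit computation. Love \cite{Love} found the unstable eigenvalues, and Guo--Hallstrom--Spirn \cite{GHS} proved nonlinear instability. Castro--C\'ordoba--G\'omez-Serrano \cite{CCG} and Hmidi--Mateu \cite{HM} constructed the secondary branches.

For $m\geq3$ there are no explicit formulas. Hassainia--Masmoudi--Wheeler \cite{HMW} continued each branch until the angular component of the relative velocity becomes arbitrarily small somewhere on the boundary. Huang--Tong--Zheng \cite{HTZ} recently constructed V-states with right-angle corners for $m\geq12$. The loss of stability along the branches was studied numerically by Burbea--Landau \cite{BL}. Motivated by this problem, Castro--G\'omez-Serrano--Pascual-Caballo \cite{CGP} proved linear instability of a traveling wave of the Burgers--Hilbert model. To our knowledge, neither instability nor secondary bifurcation has been proved on any Burbea branch with $m\geq3$. We obtain both, for every such $m$.

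\begin{theorem}[\textbf{= Theorem \ref{thm_curve}}]\label{thmC}
For each $m\geq3$, the Burbea branch extends to a continuous, locally analytic curve $(D_s,\Omega(s))$, $s\geq0$, of simply-connected V-states of area $\pi$. For $s>0$ the patch $D_s$ is $m$-fold monotone, and $\eps(D_s)\to0$ as $s\to\infty$. Consequently $D_s$ is linearly and nonlinearly unstable for all large $s$, and its number of unstable eigenvalues tends to infinity.
\end{theorem}

We call $s_*>0$ a \emph{secondary bifurcation point} if, for some $\delta>0$, the pair $(D_{s_*},\Omega(s_*))$ is a limit in $C^1$ of smooth simply-connected V-states that have area $\pi$, are symmetric about the $x_1$-axis, and do not lie on the arc $|s-s_*|<\delta$.

\begin{theorem}[\textbf{= Theorem \ref{thm_bif}}]\label{thmD}
For each $m\geq3$, the curve in Theorem~\ref{thmC} has a sequence of secondary bifurcation points $s_k\to\infty$.
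\end{theorem}

We do not locate the first unstable point of the curve. Also, the points in Theorem~\ref{thmD} are detected by modes that are not $m$-fold symmetric, but we do not prove that the new patches lose this symmetry. They do so unless the set of $m$-fold symmetric solutions branches at the same point.

\subsection{Structure of the proofs}
The main observation behind Theorem~\ref{thmA} is that the infinitesimal rotation of a monotone patch has one sign on $\gamma$. This makes \eqref{second} nonnegative on all displacements that are odd under reflection, however far $D$ is from a disk. The eigenvalue problem then becomes self-adjoint, as in the work of Grillakis \cite{Gri} and the separable Hamiltonian systems of Lin--Zeng \cite{LZ}. The passage to nonlinear instability uses high-order approximate solutions, following Grenier \cite{Gre}.

For Theorem~\ref{thmB} we compare \eqref{second} with a Schr\"odinger form whose potential is the measure $d\ell/\rho$. The velocity is log-Lipschitz, so near an almost stagnant point this measure dominates $dr/(r\log\frac1r)$. That suffices to produce many negative directions, and no information on the limiting shape is needed.

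The curve in Theorem~\ref{thmC} comes from analytic global bifurcation, as in \cite{HMW}. We need the full relative velocity to become small, so we do not require the boundary to be a polar graph. We parametrize it by the travel time instead, which makes the equation semilinear.

Theorem~\ref{thmD} follows a strategy introduced for water waves by Plotnikov \cite{Plo} and Buffoni--Dancer--Toland \cite{BDT}, who deduced bifurcation from an unbounded Morse index. To distinguish bifurcations from turning points, we compare the indices in two symmetry classes.

\subsection{Organization of the paper}
Section~\ref{sec2} treats linear and nonlinear instability, and Section~\ref{sec3} contains the lower bounds on the index. The global curve is constructed in Section~\ref{sec4}, and its bifurcation points are found in Section~\ref{sec5}.

\subsection{Notations}
We identify $\R^2$ with $\mathbb C$ when convenient. On $\partial D$, we write $d\tau:=d\ell/\rho$ and $\partial_\tau:=\nabla^\perp f\cdot\nabla$, and $\ip\cdot\cdot$ is the inner product of $L^2(\partial D,d\tau)$.

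A function is \emph{$m$-fold symmetric} if it is invariant under $R_{2\pi/m}$. It is \emph{even} or \emph{odd} according to its behavior under $x\mapsto\bar x$. We denote by $X$ the space of $m$-fold symmetric functions in $L^2(\partial D,d\tau)$ with zero mean. These are the mean-zero functions of $\tau\in\R/T\mathbb Z$, and the reflection acts by $\tau\mapsto-\tau$. We fix a H\"older exponent $\alpha\in(0,1)$.

\section{Linear and nonlinear instability of monotone V-states}\label{sec2}

In this section $D$ is an $m$-fold monotone V-state.

\subsection{Warm-up: the linearized equation}
For $x=x(\tau)\in\partial D$ and small $p$, let $\Phi(\tau,p):=x+h\vec n$, where $h$ is the small root of $h+\frac12kh^2=p/\rho$ and $k$ is the curvature at $x$. The area element in these coordinates is $d\tau\,dp$. For a small function $\sigma$ on $\partial D$, let $D^\sigma$ be the set bounded by $\{p=\sigma(\tau)\}$, so that $|D^\sigma|=|D|+\int\sigma\,d\tau$. Define
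\begin{equation}\label{def_F}
F(\sigma)(\tau):=\Big(1_{D^\sigma}*\N-\frac\Omega2|x|^2\Big)\big(\Phi(\tau,\sigma(\tau))\big).
\end{equation}
This is the $L^2(d\tau)$ gradient of
\begin{equation}\label{def_E}
\mathcal E_\Omega(\sigma):=\frac12\int_{D^\sigma}\int_{D^\sigma}\N(x-y)\,dxdy-\frac\Omega2\int_{D^\sigma}|x|^2dx.
\end{equation}
The outward flux of the relative velocity through a boundary element is $-\partial_\tau F\,d\tau$. Hence in the rotating frame the patch evolves by
\begin{equation}\label{contour}
\partial_t\sigma=-\partial_\tau F(\sigma).
\end{equation}
Since $\partial_p(f\circ\Phi)=1$ at $p=0$, the linearized equation is
\[
\partial_t\sigma=A\sigma,\qquad A:=-\partial_\tau L,\qquad L\sigma:=DF(0)\sigma=\sigma+(\sigma\,d\tau)*\N.
\]
With $\sigma=\rho h$, the quadratic form $\ip{L\sigma}\sigma$ is exactly \eqref{second}.

The operator $L$ is self-adjoint and commutes with the symmetries. The single layer operator $L-I$ gains one derivative. Thus $A$ is a bounded perturbation of $-\partial_\tau$ on every Sobolev space; it has compact resolvent on $X$, and its eigenfunctions are smooth.

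The infinitesimal rotation corresponds to the odd function
\begin{equation}\label{def_v}
v:=x^\perp\cdot\nabla f=\rho\,x^\perp\cdot\vec n=-\tfrac12\partial_\tau|x|^2,
\end{equation}
which is positive on $\gamma\cap S$. Applying $x^\perp\cdot\nabla$ to $f$ and using $x^\perp\cdot\nabla1_D=-v\,d\tau$, we get $Lv=0$.

\begin{lem}\label{lem_odd}
If $\sigma\in X$ is odd, then $\ip{L\sigma}\sigma\geq0$, with equality only for multiples of $v$.
\end{lem}

\begin{proof}
The potential $-(\sigma\,d\tau)*\N$ is odd across both sides of $S$ and tends to zero at infinity. In $S$ it therefore equals $\int_\gamma G(\cdot,y)\sigma(y)\,d\tau(y)$, where $G>0$ is the Dirichlet Green function of $S$. In particular, $Lv=0$ reads
\begin{equation}\label{green}
v(x)=\int_\gamma G(x,y)v(y)\,d\tau(y).
\end{equation}
Write $\sigma=qv$ on $\gamma$, insert \eqref{green} into $\sigma^2=q^2v\cdot v$, and symmetrize in $x$ and $y$. Since $\partial D$ consists of $2m$ copies of $\gamma$, we obtain
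\[
\ip{L\sigma}\sigma=m\int_\gamma\int_\gamma G(x,y)v(x)v(y)\big(q(x)-q(y)\big)^2d\tau(x)d\tau(y).\qedhere
\]
\end{proof}

\subsection{Counting the unstable eigenvalues}

\begin{thm}\label{thm_linear}
Every eigenvalue of $A$ on $X$ is real or purely imaginary. The eigenspaces of the positive eigenvalues have total dimension $n(D)$.
\end{thm}

\begin{proof}
Let $Y_0:=\{\chi\in X:\chi\text{ odd},\ \ip\chi v=0\}$ and $Y:=Y_0\cap H^1$. By Lemma~\ref{lem_odd} and the compactness of $L-I$, the operator $L$ is positive and invertible on $Y_0$. We claim that for $\lambda\neq0$, the kernel of $A-\lambda$ is isomorphic to the space of $\chi\in Y$ such that
\begin{equation}\label{sa}
\ip{L\partial_\tau\chi}{\partial_\tau\eta}=-\lambda^2\ip{L^{-1}\chi}\eta\quad\text{for all }\eta\in Y.
\end{equation}

Splitting $\sigma=\sigma_e+\sigma_o$ into even and odd parts, the equation $A\sigma=\lambda\sigma$ becomes
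\begin{equation}\label{system}
\lambda\sigma_e=-\partial_\tau L\sigma_o,\qquad\lambda\sigma_o=-\partial_\tau L\sigma_e.
\end{equation}
Given a solution, set $\chi:=-\lambda^{-1}L\sigma_o\in Y$. Then $\sigma_e=\partial_\tau\chi$, and $\sigma_o+\lambda L^{-1}\chi$ is a multiple of $v$. Testing the second equation with $\eta$ gives \eqref{sa}. If $\chi=0$, then $\sigma_e=0$, and so $\sigma_o=0$.

Conversely, \eqref{sa} says that $-\partial_\tau L\partial_\tau\chi+\lambda^2L^{-1}\chi=cv$ for some constant $c$. Then $\sigma_e:=\partial_\tau\chi$ and $\sigma_o:=-\lambda L^{-1}\chi+c\lambda^{-1}v$ solve \eqref{system}. This proves the claim.

Now $\ip{L^{-1}\cdot}\cdot$ is an inner product on $Y_0$ equivalent to that of $L^2$. The left side of \eqref{sa} is a symmetric form on $Y$ which differs from $\ip{\partial_\tau\cdot}{\partial_\tau\cdot}$ by a compact form. Thus \eqref{sa} is a self-adjoint eigenvalue problem for $-\lambda^2$ with discrete spectrum, and $\lambda^2$ is real. By the min-max principle, the number of its negative eigenvalues is the negative index of $L$ on $\partial_\tau Y$.

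Finally, \eqref{def_v} gives $\ip{\partial_\tau\chi}{|x|^2}=2\ip\chi v$. So $\partial_\tau Y$ consists of the even functions in $X$ that are orthogonal to $|x|^2$, and this index is $n(D)$.
\end{proof}

\subsection{Nonlinear instability}

\begin{thm}\label{thm_nonlinear}
Assume $n(D)\geq1$. Then there exist $\delta_0>0$, times $t_k$, and $m$-fold symmetric patches $D_k\to D$ in $C^\infty$ with $|D_k|=|D|$, whose evolutions under \eqref{euler} satisfy
\[
|D_k(t_k)\triangle ED|\geq\delta_0\quad\text{for every rigid motion }E.
\]
Moreover, there is a Yudovich solution $1_{D(t)}$ such that $|D(t)\triangle R_{\Omega t}D|\to0$ as $t\to-\infty$, but $D(t_0)$ is not a rigid motion of $D$ for some $t_0$.
\end{thm}

\begin{proof}
\textbf{Step 1.} We construct an approximate solution. Let $\lambda$ be the largest positive eigenvalue of $A$, with real eigenfunction $\sigma_1$. For $N\geq1$, we look for
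\[
\sigma^a=a\sigma_1+a^2\sigma_2+\dots+a^N\sigma_N,\qquad a=e^{\lambda t},
\]
with smooth $\sigma_j\in X$. For any smooth bounded set $U$, the divergence theorem gives
\begin{equation}\label{bdry}
(1_U*\N)(x)=\frac12\int_{\partial U}\N(x-y)\,(y-x)\cdot\vec n(y)\,d\ell(y)-\frac{|U|}{4\pi}.
\end{equation}
On the curves $\partial D^{\sigma^a}$, the kernel $\N$ equals $\frac1{2\pi}\log|\tau-\tau'|$ plus a smooth function of $(a,\tau,\tau')$ near the diagonal. Hence $F(\sigma^a)$ is smooth in $(a,\tau)$.

The coefficient of $a^j$ in the residual $r^a:=\lambda a\partial_a\sigma^a+\partial_\tau F(\sigma^a)$ is $(j\lambda-A)\sigma_j$ plus a smooth element of $X$ that depends only on $\sigma_1,\dots,\sigma_{j-1}$. For $j\geq2$, the number $j\lambda$ is not an eigenvalue. So we can choose the $\sigma_j$ successively to obtain $\|r^a\|_{L^\infty}\leq C_Na^{N+1}$. Note that $r^a$ has zero mean.

\textbf{Step 2.} Let $\tilde\omega(t)$ be the indicator function of $R_{\Omega t}D^{\sigma^a}$, and let $\tilde u$ be its velocity. By \eqref{contour}, it solves \eqref{euler} with a source $\mu_t$, the image of $r^ad\tau$ on the moving boundary. The corresponding force $g:=\nabla^\perp(\mu_t*\N)$ satisfies
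\[
\|g\|_{L^2}^2=-\iint\N(x-y)\,d\mu_t(x)d\mu_t(y)\leq C_Na^{2N+2}.
\]
Patches in a small $C^2$ neighborhood of $D$ have uniformly Lipschitz velocities \cite[Section 8.3]{MB}. Thus $\|\nabla\tilde u\|_{L^\infty}\leq M$ for $a\leq a_N$, where $M$ does not depend on $N$. Fix $N$ with $(N+1)\lambda>M$.

Let $\omega_k$ be the solution of \eqref{euler} with $\omega_k(-k)=\tilde\omega(-k)$, and let $u_k$ be its velocity. The two patches have equal area, so $u_k-\tilde u\in L^2$. The usual energy estimate gives
\[
\tfrac d{dt}\|u_k-\tilde u\|_{L^2}\leq M\|u_k-\tilde u\|_{L^2}+\|g\|_{L^2}.
\]
By Gr\"onwall's inequality, with $C$ independent of $k$,
\begin{equation}\label{close}
\|u_k(t)-\tilde u(t)\|_{L^2}\leq Ca^{N+1}\quad\text{for }e^{-\lambda k}\leq a\leq a_N.
\end{equation}

\textbf{Step 3.} Fix a ball $B\supset\overline D$ centered at the origin, and set
\[
\|\omega\|_*:=\sup\Big\{\int\omega\varphi\,dx:\ \varphi\in C_c^1(B),\ |\nabla\varphi|\leq1\Big\}.
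\]
This seminorm is bounded by $C\|\omega\|_{L^1}$, and also by $C\|\nabla(\omega*\N)\|_{L^2}$. We claim that
\begin{equation}\label{far}
\inf_E\|1_{D^{\sigma^a}}-1_{ED}\|_*\geq ca\quad\text{for small }a>0.
\end{equation}

Otherwise there are $a_j\to0$ and $E_j$ for which this seminorm is $o(a_j)$. After taking a subsequence and composing with a symmetry of $D$, we have $b_j:=|E_j-\mathrm{id}|\to0$. Divide by $a_j+b_j$ and pass to the limit in distributions. This gives
\[
\beta_1\sigma_1=\beta_2v+\rho\,\xi\cdot\vec n
\]
for some $\beta_1,\beta_2\in\R$ and $\xi\in\R^2$, not all zero. Averaging over the powers of $R_{2\pi/m}$ yields $\beta_1\sigma_1=\beta_2v$. Since $Av=0$ and $A\sigma_1=\lambda\sigma_1$, we get $\beta_1=\beta_2=0$, and then $\xi=0$. This contradiction proves \eqref{far}.

Choose $a_0=e^{\lambda t_0}$ so small that \eqref{close} and \eqref{far} give $\inf_E\|\omega_k(t_0)-1_{ED}\|_*\geq ca_0/2$ for all large $k$. The first assertion follows, with $D_k:=D^{\sigma^a}$ for $a=e^{-\lambda k}$ and $t_k:=t_0+k$.

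A subsequence of $\omega_k$ converges weakly to a Yudovich solution $\omega$ on $(-\infty,t_0]$, with $0\leq\omega\leq1$ and $\int\omega\leq|D|$. It still satisfies \eqref{close}, and hence the lower bound at $t_0$. In the rotating frame it converges weakly to $1_D$ as $t\to-\infty$. Its $L^2$ norm is conserved, so $\int\omega^2\geq|D|\geq\int\omega$. Thus $\omega$ is the indicator function of a set of area $|D|$, and the convergence holds in $L^1$.
\end{proof}

\section{Lower bounds on the index}\label{sec3}

For a function $\varphi$ on $\R^2$ with finite Dirichlet integral, let
\[
Q(\varphi):=\int_{\R^2}|\nabla\varphi|^2dx-\int_{\partial D}\varphi^2d\tau.
\]
Suppose that $\sigma:=\varphi|_{\partial D}$ has zero mean, and let $w:=-(\sigma\,d\tau)*\N$. Then $\int|\nabla w|^2=\ip\sigma w$ and $\int\nabla w\cdot\nabla\varphi=\ip\sigma\sigma$. Therefore
\begin{equation}\label{dual}
\ip{L\sigma}\sigma=Q(\varphi)-\int_{\R^2}|\nabla(\varphi-w)|^2dx\leq Q(\varphi).
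\end{equation}
Note also that the trace map is injective on any space where $Q$ is negative definite.

\subsection{Symmetric perturbations}

\begin{thm}\label{thm_index}
Let $D$ be an $m$-fold monotone V-state.
\begin{enumerate}
\item[(a)] If $\eps(D)\leq1$, then $n(D)\geq c_m\sqrt{\log(1/\eps(D))}-C_m$.
\item[(b)] If $T(D)>8\pi k$ for an integer $k\geq1$, then $n(D)\geq k-1$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Rescale so that $\operatorname{diam}\gamma=1$, and write $\eps=\eps(D)=e^{-\Lambda}$. All constants below depend only on $m$, and we may assume that $\Lambda$ is large.

Pick $x_0\in\gamma$ with $\rho(x_0)=\eps$. Its orbit under the symmetry group has at most $2m$ points. Let $r(x)$ be the distance from $x$ to this orbit. A connected set of diameter $1$ cannot be covered by $2m$ disks of radius $\frac1{8m}$, so $r$ takes every value in $[0,\frac1{8m}]$ on $\gamma$.

Since $|D|\leq C$ and $0<\Omega<\frac12$, the field $\nabla f$ is log-Lipschitz with a uniform constant. Hence
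\[
\rho(x)\leq Cr(x)\log\frac1{r(x)}\leq C\Lambda\,r(x)\quad\text{if }x\in\partial D\text{ and }\eps\leq r(x)\leq\sqrt\eps.
\]
For a Lipschitz function $g$ supported in $[\Lambda/2,\Lambda]$, set $\varphi_g:=g(\log\frac1r)$. This function is even and $m$-fold symmetric. Since $r$ is $1$-Lipschitz along $\gamma$, we have
\[
\int_{\R^2}|\nabla\varphi_g|^2dx\leq4\pi m\int(g')^2dt,\qquad
\int_{\partial D}\varphi_g^2\,d\tau\geq\int_\eps^{\sqrt\eps}\frac{g(\log\frac1r)^2}{C\Lambda r}\,dr=\frac1{C\Lambda}\int g^2dt.
\]

Choose as many disjoint subintervals of $[\Lambda/2,\Lambda]$ of length $C_1\sqrt\Lambda$ as possible. Let $\mathcal G$ be the span of their first Dirichlet eigenfunctions, extended by zero. If $C_1$ is large, then
\begin{equation}\label{bumps}
\dim\mathcal G\geq c\sqrt\Lambda-1,\qquad Q(\varphi_g)\leq-\frac1{2C\Lambda}\int g^2dt\quad\text{for }g\in\mathcal G.
\end{equation}
Imposing the two constraints $\int\varphi_g\,d\tau=\int|x|^2\varphi_g\,d\tau=0$ and applying \eqref{dual} proves (a).

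(b) The map $x\mapsto x^m$ identifies $m$-fold symmetric functions with functions on the Riemann sphere. It turns $Q/m$ into $\int|\nabla\varphi|^2-\int\varphi^2d\mu$, where $\mu$ is a measure of mass $T$ with smooth density on a smooth closed curve.

By Karpukhin--Nadirashvili--Penskoi--Polterovich \cite{KNPP}, the Laplace eigenvalues $0=\lambda_0<\lambda_1\leq\cdots$ of any smooth metric of area $T$ on the sphere satisfy $\lambda_k\leq8\pi k/T$. We approximate $\mu$ by smooth positive densities of mass $T$ concentrating on the curve, and view these as conformal metrics. The corresponding forms converge to $\int\varphi^2d\mu$ uniformly on bounded sets of $H^1$. Thus $\int|\nabla\varphi|^2\leq\frac{8\pi k}T\int\varphi^2d\mu$ on some space of dimension $k+1$, and $Q$ is negative definite there.

By \eqref{dual}, $L$ has negative index at least $k$ on $X$. By Lemma~\ref{lem_odd}, the same holds on the even part of $X$. The impulse constraint lowers the index by at most one.
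\end{proof}

\subsection{Perturbations that break the symmetry}
Let $X^\perp$ be the space of even functions in $L^2(\partial D,d\tau)$ whose average over the powers of $R_{2\pi/m}$ vanishes. Such functions have zero mean. We denote by $n^\perp(D)$ the negative index of $L$ on $X^\perp$.

\begin{prop}\label{prop_perp}
Let $m\geq3$, and let $D_j$ be simply-connected $m$-fold monotone V-states with $\eps(D_j)\to0$. Then $n^\perp(D_j)\to\infty$.
\end{prop}

\begin{proof}
Normalize again so that $\operatorname{diam}\gamma=1$. Let $\varphi$ be even, $m$-fold symmetric, Lipschitz, and compactly supported in $\R^2\setminus\{0\}$. The trace of $\varphi\,x_1/|x|$ belongs to $X^\perp$. The quadratic form $e\mapsto Q(\varphi\,e\cdot x/|x|)$ on $\R^2$ is invariant under $R_{2\pi/m}$, so it is isotropic. Summing over two orthogonal directions gives
\begin{equation}\label{twist}
2Q\Big(\varphi\frac{x_1}{|x|}\Big)=Q(\varphi)+\int_{\R^2}\frac{\varphi^2}{|x|^2}dx.
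\end{equation}
By \eqref{dual}, it suffices to make the right side negative definite on spaces of growing dimension. After passing to subsequences, there are two cases.

\textbf{Case 1.} We have $\min_{\partial D_j}|x|\geq\delta>0$. Take $\varphi=\varphi_g$ with $g\in\mathcal G$ as in \eqref{bumps}. Its support lies in $\{r\leq\sqrt\eps\}$, so the last term in \eqref{twist} is at most $C\delta^{-2}e^{-\Lambda}\int g^2$. For large $\Lambda$, the negative term in \eqref{bumps} dominates it.

\textbf{Case 2.} We have $\min_{\partial D_j}|x|\to0$. Since $\max_{\partial D_j}|x|\geq\frac12$, the range $I_j$ of $\log|x|$ on $\gamma$ is an interval whose length tends to infinity. Take $\varphi=g(\log|x|)$ with $g$ supported in $I_j$. By \eqref{def_v} and Lemma~\ref{lem_radial} below, $\big|\partial_\tau\log|x|\big|\leq c_0:=\frac{3\pi}{8\sqrt2}$. There are $2m$ copies of $\gamma$, so the right side of \eqref{twist} is at most
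\[
2\pi\int(g')^2dt-\Big(\frac{2m}{c_0}-2\pi\Big)\int g^2dt.
\]
Since $6/c_0>7>2\pi$, the negative index of this form on $H_0^1(I_j)$ tends to infinity.
\end{proof}

It remains to prove the bound on the radial velocity used in Case 2.

\begin{lem}\label{lem_radial}
If $m\geq3$ and $D$ is a bounded $m$-fold symmetric set, then $|x^\perp\cdot\nabla(1_D*\N)|\leq\frac{3\pi}{8\sqrt2}|x|^2$.
\end{lem}

\begin{proof}
By scaling and rotation we may take $x=1\in\mathbb C$. Averaging the Cauchy kernel over the rotations, we see that the quantity to be estimated is
\[
\frac1{2\pi}\Big|\int_D\operatorname{Im}\frac1{1-y^m}\,dy\Big|.
\]
On the circle $|y|=r$, the integrand has mean zero and mean square $\frac{q^2}{2(1-q^2)}$, where $q:=\min(r,1/r)^m$. Its angular integral over any subset of the circle is thus at most $\pi q/\sqrt{2(1-q^2)}$ in absolute value. Integrating against $r\,dr$ gives the bound
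\[
\frac1{2\sqrt2}\int_0^1\frac{t^{m+1}+t^{m-3}}{\sqrt{1-t^{2m}}}\,dt\leq\frac1{2\sqrt2}\int_0^1\frac{t^2+1}{\sqrt{1-t^2}}\,dt=\frac{3\pi}{8\sqrt2}.\qedhere
\]
\end{proof}

\section{Instability along the Burbea curves}\label{sec4}

We use two known results. The first concerns the single layer potential
\[
\mathcal S[z]\mu(\theta):=\int_0^{2\pi}\N\big(z(\theta)-z(\theta')\big)\mu(\theta')\,d\theta'.
\]
By an \emph{embedding} we mean an injective map $z:\R/2\pi\mathbb Z\to\mathbb C$ whose derivative does not vanish.

\begin{prop}[Lanza de Cristoforis--Rossi \cite{LR}]\label{prop_layer}
For $k\geq1$, the map $(z,\mu)\mapsto\mathcal S[z]\mu$ is real-analytic from $\{C^{k,\alpha}\text{ embeddings}\}\times C^{k-1,\alpha}$ to $C^{k,\alpha}$.
\end{prop}

The second is the global bifurcation theorem of Dancer and Buffoni--Toland \cite[Theorem 9.1.1]{BT}, with the compactness alternative in the form given in \cite[Theorem 6]{CSV}.

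\begin{prop}\label{prop_global}
Let $\mathcal F(w,\Omega)$ be a real-analytic map between Banach spaces, defined on an open set $\mathcal O$, with a line of trivial zeros. Assume that $\mathcal F_w$ is Fredholm of index $0$ at every zero. Assume that $\mathcal O$ is a union of closed bounded sets $\mathcal O_j$, each of which meets the zero set in a compact set. Suppose that at one trivial zero the Crandall--Rabinowitz conditions hold, and that $\Omega$ is not constant on the local branch. Then a half of that branch extends to a continuous curve of zeros, parametrized by $s\geq0$, such that:
\begin{enumerate}
\item[(a)] It has an analytic reparametrization near each point, and $\mathcal F_w$ is invertible outside a discrete set of parameters.
\item[(b)] Either it is periodic, or it eventually leaves every $\mathcal O_j$.
\item[(c)] If two different parameters give the same zero, and $\mathcal F_w$ is invertible there, then the curve is periodic and they differ by a multiple of its period.
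\end{enumerate}
\end{prop}

\begin{thm}\label{thm_curve}
For $m\geq3$, the Burbea branch extends to a continuous, locally analytic curve $(D_s,\Omega(s))$ of simply-connected V-states of area $\pi$. They are $m$-fold monotone for $s>0$, and $\eps(D_s)\to0$ as $s\to\infty$. In particular $n(D_s)\to\infty$, and Theorem~\ref{thm_nonlinear} applies for all large $s$.
\end{thm}

\begin{proof}
\textbf{Step 1.} We set up the equation. Let $\mathcal X$ be the space of $2\pi$-periodic $z\in C^{1,\alpha}$ with
\[
z(\theta+2\pi/m)=e^{2\pi i/m}z(\theta),\qquad z(-\theta)=\overline{z(\theta)}.
\]
Let $\mathcal Y$ be the space of $C^\alpha$ functions with the first symmetry and with $z(-\theta)=-\overline{z(\theta)}$. Then $\partial_\theta:\mathcal X\to\mathcal Y$ is an isomorphism.

Let $\mathcal O$ consist of the triples $(z,\kappa,\Omega)$ such that $z\in\mathcal X$ is a counterclockwise embedding, $\kappa>0$, and $\Omega<\frac12$. If $D$ is the domain enclosed by $z$, the relative velocity on its boundary is $\nabla^\perp f\circ z=-\mathcal S[z]z'-i\Omega z$. With $w=(z,\kappa)$, define
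\[
\mathcal F(z,\kappa,\Omega):=\big(z'-\kappa\,\nabla^\perp f\circ z,\ |D|-\pi\big)\in\mathcal Y\times\R.
\]
Its zeros are V-states parametrized so that $d\tau=\kappa\,d\theta$. The trivial zeros are $z=e^{i\theta}$, $\kappa=2/(1-2\Omega)$.

By Proposition~\ref{prop_layer}, $\mathcal F$ is analytic, and $\mathcal F_w$ is a compact perturbation of an isomorphism. The same proposition, applied repeatedly to $z'=\kappa\nabla^\perp f\circ z$, shows that every zero is smooth. It also shows that continuous or analytic families of zeros are continuous or analytic in every $C^{k,\alpha}$.

We define $\mathcal O_j$ by the conditions
\[
\|z\|_{C^{1,\alpha}}\leq j,\quad|z(\theta)-z(\theta')|\geq\tfrac1j|e^{i\theta}-e^{i\theta'}|,\quad\tfrac1j\leq\kappa\leq j,\quad-j\leq\Omega\leq\tfrac12-\tfrac1j.
\]
On $\mathcal O_j$ the field $\nabla f$ is uniformly log-Lipschitz. So the zeros in $\mathcal O_j$ are bounded in $C^{1,\beta}$ for all $\beta<1$, and they form a compact set.

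\textbf{Step 2.} We describe $\mathcal F_w$ at a zero. Write the variation of $z$ as $\rho^{-1}\sigma\vec n+bz'$, where $\sigma$ is even and $b$ is odd. The normal component of $z'-\kappa\nabla^\perp f\circ z$ is $\kappa|z'|^{-1}\partial_\theta(f\circ z)$, and its linearization is $\kappa|z'|^{-1}\partial_\theta L\sigma$. The area has linearization $\int\sigma\,d\tau$. When $\sigma=0$, the linearization of the first equation is $(b'-\dot\kappa/\kappa)z'$, and $(b,\dot\kappa)\mapsto b'-\dot\kappa/\kappa$ is a bijection onto the even functions. Thus $\mathcal F_w$ is triangular, and
\begin{equation}\label{kernel}
\ker\mathcal F_w\cong\{\sigma\in X:\ \sigma\text{ even},\ L\sigma\text{ constant}\}.
\end{equation}

On the unit disk,
\begin{equation}\label{disk}
L\cos k\theta=\Big(1-\frac1{k(1-2\Omega)}\Big)\cos k\theta,
\end{equation}
and this multiplier has a simple zero at $\Omega_k$. Hence the Crandall--Rabinowitz conditions hold at each $\Omega_{km}$, and $\mathcal F_w$ is invertible at all other trivial zeros. The nontrivial zeros near the disk at $\Omega_{km}$ form one curve, on which
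\begin{equation}\label{local}
|z|=1+s\cos km\theta+O(s^2)\quad\text{in }C^2.
\end{equation}
For $k=1$ this is the Burbea branch. Its angular velocity is $\Omega_m-\frac{m-1}4s^2+O(s^3)$ \cite{Su}, which is not constant. Proposition~\ref{prop_global} therefore extends the half-branch $s>0$ to a global curve.

\textbf{Step 3.} We show that $D_s$ is monotone for all $s>0$. By injectivity and symmetry, $z(\theta)$ lies on a symmetry axis only if $\theta\in\frac\pi m\mathbb Z$, and $z$ never vanishes. By continuity, $z([0,\frac\pi m])=\partial D_s\cap\overline S$ along the whole curve. So we need to show that $v=-\frac1{2\kappa}\partial_\theta|z|^2$ is positive on $(0,\frac\pi m)$. This is true for small $s>0$ by \eqref{local}.

Suppose it first fails at $s_1>0$. Then $v\geq0$ on $\gamma$ at $s_1$, and \eqref{green} holds, since its derivation used only the symmetries. If $v\not\equiv0$, the right side of \eqref{green} is a positive superharmonic function in $S$. It is then at least $c\operatorname{dist}(x,\partial S)$ near the endpoints of $\gamma$, where $\gamma$ meets $\partial S$ at right angles. Thus $v>0$ on $(0,\frac\pi m)$, with simple zeros at both ends. This property is open in $C^1$, which contradicts the choice of $s_1$.

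Hence $v\equiv0$, and $D_{s_1}$ is the disk. By Step 2, for $s$ slightly below $s_1$ the curve lies on a branch \eqref{local}. Monotonicity forces $k=1$ and a positive amplitude. So the zero with parameter $s$ is also the zero with parameter $t(s)>0$, where $t(s)\to0$ as $s\uparrow s_1$. The differences $s-t(s)$ tend to $s_1$ from below, so they cannot all be multiples of one period. This contradicts Proposition~\ref{prop_global}(c).

In particular the curve never returns to the disk, so it eventually leaves every $\mathcal O_j$.

\textbf{Step 4.} Suppose that $\eps(D_s)\geq\eps_0>0$ along a sequence $s\to\infty$. Rescale these patches so that $\operatorname{diam}\gamma=1$. They lie in a fixed ball and have $0<\Omega<\frac12$. So $f$ is locally bounded in $C^{1,\alpha}$, while $|\nabla f|\geq\eps_0$ on $\partial D_s$.

By the implicit function theorem, $\partial D_s$ is a single graph with uniform $C^{1,\alpha}$ bounds in a neighborhood of fixed size around each of its points. Consequently its length, the area $|D_s|$, and $2\pi\kappa=\int d\ell/\rho$ are bounded above and below. Moreover $z$ is bounded in $C^{1,\alpha}$ and uniformly bi-Lipschitz. The identity $(1-2\Omega)|D_s|=\int\rho\,d\ell$ keeps $\Omega$ away from $\frac12$.

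After scaling back to area $\pi$, the sequence stays in one set $\mathcal O_j$, a contradiction. Thus $\eps(D_s)\to0$, and Theorem~\ref{thm_index} gives $n(D_s)\to\infty$.
\end{proof}

\section{Secondary bifurcation along the Burbea curves}\label{sec5}

\begin{thm}\label{thm_bif}
For $m\geq3$, the set of secondary bifurcation points of the curve in Theorem~\ref{thm_curve} is unbounded.
\end{thm}

\begin{proof}
In the variable $\theta$, the operator associated with $D_s$ is $L_s=I+\kappa_s\mathcal S[z_s]$, and it acts on the fixed space $X^\perp$. On $X^\perp\cap C^\alpha$ this is a locally analytic family of Fredholm operators of index $0$, and it has the same kernel there as in $L^2$.

At $s=0$, by \eqref{disk}, its eigenvalues on $X^\perp$ are $1-m/k$ with $m\nmid k$. Thus $L_0$ is invertible. By the analytic Fredholm theorem, $L_s$ is invertible on $X^\perp$ outside a discrete set of parameters, and $n^\perp(D_s)$ is locally constant off that set.

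By Proposition~\ref{prop_perp}, $n^\perp(D_s)\to\infty$. Hence there are arbitrarily large $s_*$ at which $n^\perp(D_s)$ has different left and right limits. Lemma~\ref{lem_jump} below shows that these are secondary bifurcation points.
\end{proof}

The lemma is needed because $s_*$ may also be a turning point or a singular point of the curve, so that the usual bifurcation theorems do not apply.

\begin{lem}\label{lem_jump}
If $s_*>0$ is not a secondary bifurcation point, then $n^\perp(D_s)$ has equal left and right limits at $s_*$.
\end{lem}

\begin{proof}
Let $i(s)$ be the negative index of $L_s$ on all even functions with zero mean, and let $i_m(s)$ be its negative index on the $m$-fold symmetric ones. Then $n^\perp(D_s)=i(s)-i_m(s)$.

By Proposition~\ref{prop_global}(a), \eqref{kernel} and the preceding proof, both forms are nondegenerate for $0<|s-s_*|<\delta$ if $\delta$ is small. On each of these two half-arcs the zeros of $\mathcal F$ are locally graphs over $\Omega$, and the curve is injective by Proposition~\ref{prop_global}(c). So $\Omega(s)$ is strictly monotone on each half-arc. Write $\Omega_*:=\Omega(s_*)$.

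\textbf{Step 1.} We reduce to finite dimensions. Use the coordinates of Section~\ref{sec2} around $D_{s_*}$, and let $H$ be the space of even $\sigma\in C^{1,\alpha}$ with zero mean. The critical points of $\mathcal E_\Omega$ on $H$ near $0$ are V-states of area $\pi$ that are symmetric about the $x_1$-axis. They have $\rho>0$, so they are smooth by the bootstrap in Section~\ref{sec4}.

The gradient of $\mathcal E_\Omega$ is $F$ minus its mean. By \eqref{bdry} and Proposition~\ref{prop_layer}, it is an analytic map into $H$. Its derivative at $(0,\Omega_*)$ is a symmetric compact perturbation of the identity. Let $Z$ be the kernel of this derivative, and let $Z_m\subset Z$ be the subspace of $m$-fold symmetric functions.

The Lyapunov--Schmidt reduction gives smooth functions $e_\Omega$ near $0\in Z$, whose critical points correspond to those of $\mathcal E_\Omega$ and have the same critical values. The gradient preserves $m$-fold symmetry, so $e_\Omega|_{Z_m}$ is the reduced function of the symmetric problem.

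At the critical point corresponding to $D_s$, the Hessian of $\mathcal E_{\Omega(s)}$ is the form \eqref{second} for $D_s$, and it depends continuously on $s$ as an operator on $L^2$. The Hessian of $e_{\Omega(s)}$ is its Schur complement with respect to an invertible block of constant index. Hence, for $s\neq s_*$, this critical point is nondegenerate for both $e_{\Omega(s)}$ and $e_{\Omega(s)}|_{Z_m}$. Its two Morse indices differ from $i(s)$ and $i_m(s)$ by constants independent of $s$.

\textbf{Step 2.} Since $s_*$ is not a bifurcation point, all critical points near $(0,\Omega_*)$ lie on the arc. In particular $0$ is an isolated critical point of $e_{\Omega_*}$ and of $e_{\Omega_*}|_{Z_m}$. A small ball is then an isolating neighborhood for both gradient flows when $\Omega$ is close to $\Omega_*$, and both Conley indices are independent of $\Omega$ \cite{Con}. There are two cases.

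\textbf{Case 1.} The half-arcs lie on opposite sides of $\Omega_*$. For each $\Omega\neq\Omega_*$ near $\Omega_*$ there is exactly one critical point in the ball, and the Conley index is a sphere whose dimension is the Morse index. Thus neither $i$ nor $i_m$ changes at $s_*$.

\textbf{Case 2.} The half-arcs lie on the same side of $\Omega_*$. On the other side there are no critical points, so both Conley indices are trivial. Take $s_-<s_*<s_+$ close to $s_*$ with $\Omega(s_-)=\Omega(s_+)$. The two corresponding critical points must cancel in homology, in both $Z$ and $Z_m$. So they have different critical values, and in each space the higher one has Morse index exactly one more than the lower one. The critical values are the same in the two spaces, and therefore
\[
i(s_+)-i(s_-)=i_m(s_+)-i_m(s_-).
\]

In both cases $i-i_m$ takes the same value on the two sides of $s_*$.
\end{proof}

\begin{thebibliography}{99}

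\bibitem{BDT} B.~Buffoni, E.~N. Dancer, and J.~F. Toland. The sub-harmonic bifurcation of Stokes waves. \emph{Arch. Ration. Mech. Anal.}, 152, 2000.

\bibitem{BT} B.~Buffoni and J.~F. Toland. \emph{Analytic theory of global bifurcation}. Princeton University Press, 2003.

\bibitem{Bur} J.~Burbea. Motions of vortex patches. \emph{Lett. Math. Phys.}, 6, 1982.

\bibitem{BL} J.~Burbea and M.~Landau. The Kelvin waves in vortex dynamics and their stability. \emph{J. Comput. Phys.}, 45, 1982.

\bibitem{CCG} A.~Castro, D.~C\'ordoba, and J.~G\'omez-Serrano. Uniformly rotating analytic global patch solutions for active scalars. \emph{Ann. PDE}, 2, 2016.

\bibitem{CGP} A.~Castro, J.~G\'omez-Serrano, and M.~M.~G. Pascual-Caballo. Linear instability of a Burgers--Hilbert traveling wave. arXiv:2605.03920, 2026.

\bibitem{CJ} K.~Choi and I.-J. Jeong. Stability and instability of Kelvin waves. \emph{Calc. Var. Partial Differential Equations}, 61, 2022.

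\bibitem{Con} C.~Conley. \emph{Isolated invariant sets and the Morse index}. American Mathematical Society, 1978.

\bibitem{CSV} A.~Constantin, W.~Strauss, and E.~V\u{a}rv\u{a}ruc\u{a}. Global bifurcation of steady gravity water waves with critical layers. \emph{Acta Math.}, 217, 2016.

\bibitem{DZ} G.~S. Deem and N.~J. Zabusky. Vortex waves: stationary ``V-states'', interactions, recurrence, and breaking. \emph{Phys. Rev. Lett.}, 40, 1978.

\bibitem{Dri} D.~G. Dritschel. The stability and energetics of corotating uniform vortices. \emph{J. Fluid Mech.}, 157, 1985.

\bibitem{GPSY} J.~G\'omez-Serrano, J.~Park, J.~Shi, and Y.~Yao. Symmetry in stationary and uniformly rotating solutions of active scalar equations. \emph{Duke Math. J.}, 170, 2021.

\bibitem{Gre} E.~Grenier. On the nonlinear instability of Euler and Prandtl equations. \emph{Comm. Pure Appl. Math.}, 53, 2000.

\bibitem{Gri} M.~Grillakis. Linearized instability for nonlinear Schr\"odinger and Klein--Gordon equations. \emph{Comm. Pure Appl. Math.}, 41, 1988.

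\bibitem{GHS} Y.~Guo, C.~Hallstrom, and D.~Spirn. Dynamics near an unstable Kirchhoff ellipse. \emph{Comm. Math. Phys.}, 245, 2004.

\bibitem{HMW} Z.~Hassainia, N.~Masmoudi, and M.~H. Wheeler. Global bifurcation of rotating vortex patches. \emph{Comm. Pure Appl. Math.}, 73, 2020.

\bibitem{HM} T.~Hmidi and J.~Mateu. Bifurcation of rotating patches from Kirchhoff vortices. \emph{Discrete Contin. Dyn. Syst.}, 36, 2016.

\bibitem{HMV} T.~Hmidi, J.~Mateu, and J.~Verdera. Boundary regularity of rotating vortex patches. \emph{Arch. Ration. Mech. Anal.}, 209, 2013.

\bibitem{HTZ} D.~Huang, J.~Tong, and X.~Zheng. Uniformly rotating vortex patches with 90-degree corners. arXiv:2608.13134, 2026.

\bibitem{KNPP} M.~Karpukhin, N.~Nadirashvili, A.~V. Penskoi, and I.~Polterovich. An isoperimetric inequality for Laplace eigenvalues on the sphere. \emph{J. Differential Geom.}, 118, 2021.

\bibitem{LR} M.~Lanza de Cristoforis and L.~Rossi. Real analytic dependence of simple and double layer potentials upon perturbation of the support and of the density. \emph{J. Integral Equations Appl.}, 16, 2004.

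\bibitem{LZ} Z.~Lin and C.~Zeng. Separable Hamiltonian PDEs and turning point principle for stability of gaseous stars. \emph{Comm. Pure Appl. Math.}, 75, 2022.

\bibitem{Love} A.~E.~H. Love. On the stability of certain vortex motions. \emph{Proc. London Math. Soc.}, 25, 1893.

\bibitem{LW} P.~Luzzatto-Fegiz and C.~H.~K. Williamson. Determining the stability of steady two-dimensional flows through imperfect velocity-impulse diagrams. \emph{J. Fluid Mech.}, 706, 2012.

\bibitem{MB} A.~J. Majda and A.~L. Bertozzi. \emph{Vorticity and incompressible flow}. Cambridge University Press, 2002.

\bibitem{Plo} P.~I. Plotnikov. Nonuniqueness of solutions of the problem of solitary waves and bifurcation of critical points of smooth functionals. \emph{Math. USSR-Izv.}, 38, 1992.

\bibitem{SS} P.~G. Saffman and R.~Szeto. Equilibrium shapes of a pair of equal uniform vortices. \emph{Phys. Fluids}, 23, 1980.

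\bibitem{Su} C.~H. Su. Motion of fluid with constant vorticity in a singly-connected region. \emph{Phys. Fluids}, 22, 1979.

\bibitem{Tang} Y.~Tang. Nonlinear stability of vortex patches. \emph{Trans. Amer. Math. Soc.}, 304, 1987.

\bibitem{Wan} Y.~H. Wan. The stability of rotating vortex patches. \emph{Comm. Math. Phys.}, 107, 1986.

\end{thebibliography}

\end{document}
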